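# The circular law without a density: symmetric variance profiles and Bernoulli band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic eigenvalue distribution of a non-Hermitian random matrix with independent entries and a symmetric variance profile whose row sums are of order one and whose largest entry is $o(1/\log N)$. The entries may have any law of mean zero and finite variance. In particular, the circular law holds for independent signs on the directed edges of any regular graph of degree $d\gg\log N$. We also prove the circular law for Bernoulli band matrices at every bandwidth $W\to\infty$. The best previous result required $W\ge N^{0.92\ldots}$.

## 1. Introduction

Let $\xi$ be a complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Let $S=(s_{ij})$ be a nonnegative $N\times N$ matrix, and put $\varepsilon=\max s_{ij}$. We study the empirical eigenvalue distribution $\mu_X$ of
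$$X=(\sqrt{s_{ij}}\,\xi_{ij}),$$
where all $\xi_{ij}$ are independent copies of $\xi$.

### Previous results

For constant $S$, Tao and Vu [TV2] proved the circular law for every such $\xi$. Motivated by neural networks, Aljadeff, Renfrew and Stern [ARS] treated positive block-constant profiles. Cook, Hachem, Najim and Renfrew [CHNR] treated admissible profiles with $\varepsilon=O(1/N)$, assuming more than four moments. Tikhomirov [T, Problems 8 and 9] asked which sparser profiles give the circular law for every $\xi$.

Han and Song [HS] recently settled the case of continuous entries. They need only $\varepsilon\to0$, provided $\xi$ satisfies a Dini condition, which excludes atoms. They also showed that atoms are a real obstruction: for each $\alpha<1/3$ there are doubly stochastic profiles with $\varepsilon\le N^{-\alpha}$ and a three-valued $\xi$ for which $\mu_X\to\delta_0$.

For entries with atoms, the circular law on sparse deterministic supports was known in one-dimensional geometries.

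- For periodic block-tridiagonal matrices with full $W\times W$ blocks and real subgaussian entries, Han [H2] proved it for $W\gg\log N$, improving [JJLO].
- For scalar band matrices with $\pm1$ entries, Han [H1] proved it for $W\ge N^\alpha$ with $\alpha>0.9206\ldots$. The conjectured range $W\to\infty$ is stated as open in [H1, H2].

### New results

Distinct monomials in the $\xi_{ij}$ occurring in the determinant are orthogonal, so
$$\mathbb E|\det(X-z)|^2=\operatorname{per}(S+|z|^2I).\tag{1}$$
The function $U_S(z)=\frac1{2N}\log\operatorname{per}(S+|z|^2I)$ is therefore subharmonic. It is the logarithmic potential of a rotation-invariant probability measure $\nu_S=\frac1{2\pi}\Delta U_S$. For a fixed $\kappa>0$ we assume
$$S=S^{T},\qquad \kappa\le\sum_js_{ij}\le1\quad\text{for all }i.\tag{2}$$
Only the variances are symmetric. The entries $X_{ij}$ and $X_{ji}$ are independent.

**Theorem A.** *Let $\xi$ have mean zero and variance one. Let $S=S_N$ satisfy (2) and $\varepsilon\log N\to0$. Then almost surely $\int f\,d\mu_X-\int f\,d\nu_S\to0$ for all bounded continuous $f$. If $S$ is doubly stochastic, $\mu_X$ converges almost surely to the circular law.*

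This covers all undirected regular graphs of degree $d\gg\log N$, symmetric band profiles in every dimension, and the block model above. By the example in [HS], symmetry cannot simply be dropped. For scalar bands we can also remove the logarithm.

**Theorem B.** *Let $s_{ij}=(2W+1)^{-1}$ if $i,j\in\mathbb Z/N\mathbb Z$ are at distance at most $W$, and $s_{ij}=0$ otherwise, where $2W+1\le N$. Suppose that $\mathbb E\log(1/|\xi|)<\infty$ or that $\mathbb P(\xi=0)>0$. If $W\to\infty$ at any rate, then $\mu_X$ converges in probability to the circular law.*

Every finitely supported $\xi$ is allowed. Both theorems rest on the following estimate.

**Theorem C.** *For every $\xi$, $\kappa$, $z\ne0$ and $\delta>0$ there is $c>0$ such that, if $N\ge2$, (2) holds and $\varepsilon\log N\le c$, then*
$$\mathbb P\Big(\Big|\tfrac1N\log|\det(X-z)|-U_S(z)\Big|>\delta\Big)\le e^{-c/\varepsilon}.$$

We do not settle whether $\varepsilon\to0$ suffices in Theorem A, or whether symmetry can be dropped for doubly stochastic profiles with $\varepsilon\le N^{-\alpha}$, $\alpha>1/3$.

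### Method

We take from [HS] the idea of comparing the determinant with (1). Our proof of that comparison is different and has three steps.

1. A Fourier inequality lets us add Gaussian noise to a random fraction of the entries, at the price of destroying a small random set of rows and columns (Section 3). This builds on the thinning arguments of Halász [Ha], Kahn–Komlós–Szemerédi [KKS] and Hunter–Kwan–Sauermann [HKS].
2. Stable polynomials bound the noisy determinant from below by an infimum of weighted, regularized determinants of $X-z$ (Section 4).
3. We bound these regularized determinants simultaneously for all weights, by cutting the range of the weights into bounded windows (Sections 5 and 6).

### Notation

Fix $z\neq0$, and put $q=|z|^2$ and $Y=X-zI$. The circular potential is $U_\circ=(q-1)/2$ for $q\le1$ and $U_\circ=\frac12\log q$ for $q>1$.

We write $H_{I,J}$ for submatrices, $H_A=H_{A,A}$, $S(A,B)=\sum_{i\in A,j\in B}s_{ij}$ and $x(A)=\sum_{i\in A}x_i$. Empty determinants and permanents equal $1$. Complex Gaussians are centered and rotation invariant.

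An event holds *with high probability* (w.h.p.) if, for some $c>0$ depending only on the fixed parameters, it has probability at least $1-e^{-c/\varepsilon}$ whenever $\varepsilon\log N\le c$. Such bounds survive a union over polynomially many events. Since $\varepsilon\ge\kappa/N$, a failure probability $e^{-cN}$ is also acceptable.

## 2. Permanents

The equation for $v$ below is the symmetric case of the self-consistent equations of [ARS, CHNR]. Its use in estimating permanents follows [HS]. We need a version that is uniform over principal submatrices.

**Lemma 1.** *There is $C_q\ge1$ with the following property. If $\delta\in(0,1)$, (2) holds and $\varepsilon$ is small in terms of $q,\delta$, then there are numbers $|w_i|\le C_q$ such that*
$$\log\operatorname{per}(S+qI)\le\sum_iw_i+\delta N,\tag{3}$$
$$\log\operatorname{per}(S_A+qI)\ge\sum_{i\in A}\big(w_i-\delta-C_qS(i,A^c)\big)\quad\text{for all }A\subset[N].\tag{4}$$
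*If $S$ is doubly stochastic, one can take $w_i=2U_\circ$.*

*Proof.* Let $\eta\in(0,1)$ be small. By Brouwer's theorem there is $v\in[0,\frac1{2\sqrt q}]^N$ with
$$v_i=\frac{m_i}{q+m_i^2},\qquad m_i=\eta+(Sv)_i.$$
Put $\theta_i=v_im_i<1$ and $w_i=\log(q+m_i^2)-\theta_i$. If $S$ is doubly stochastic we may take $v$ constant. Then $m_i^2\to(1-q)_+$ and $w_i\to2U_\circ$ as $\eta\to0$, so the last assertion follows from the others.

*Lower bound.* The Schrijver–Gurvits inequality [G] states that, for $H\ge0$ and doubly stochastic $D$,
$$\log\operatorname{per}H\ge\sum_{i,j}\Big[D_{ij}\log\frac{H_{ij}}{D_{ij}}+(1-D_{ij})\log(1-D_{ij})\Big].$$
For $i\ne j$ in $A$ take $D_{ij}=s_{ij}v_iv_j$. Take $D_{ii}=1-t_i$, where $t_i=\sum_{j\in A\setminus i}D_{ij}\le\theta_i$. Using $(1-x)\log(1-x)\ge-x$ off the diagonal, we obtain the lower bound $\sum_{i\in A}g_i(t_i)$, where
$$g_i(t)=t\log\frac t{v_i^2}-t+(1-t)\log\frac q{1-t}.$$
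We have $g_i(\theta_i)=w_i$ and $g_i'\le1+\log(1+m_i^2/q)$ on $(0,\theta_i]$. Also $\theta_i-t_i=O_q(\eta+\varepsilon+S(i,A^c))$. This proves (4).

*Upper bound.* If $H\ge0$ has entries at most $h$ and row sums $r_i$, then
$$\log\operatorname{per}H\le\sum_i\int_0^1\log(h+tr_i)\,dt.\tag{5}$$
This is Radhakrishnan's argument [R]. Sample a permutation $\pi$ with weight $\prod H_{i\pi(i)}$, so that $\log\operatorname{per}H=\operatorname{Ent}(\pi)+\sum_i\mathbb E\log H_{i\pi(i)}$. Reveal the values $\pi(i)$ at independent uniform times. By the chain rule and Jensen's inequality, row $i$ contributes at most the expected logarithm of its sum over the unused columns. Given $\pi$ and the time $1-t$ of row $i$, this sum has mean at most $h+tr_i$. Jensen's inequality gives (5).

Fix a small $\tau>0$. Apply (5) to $(s_{ij}/m_j)_{i,j\in A}$, and define $r_i(A)=\sum_{j\in A}s_{ij}/m_j\le1/\eta$ for all $i\in[N]$. For small $\varepsilon$ we get $\operatorname{per}S_A\le\prod_{i\in A}m_i(r_i(A)+\tau)/e$. Since $\sum_iv_ir_i(A)\le|A|$,
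$$\operatorname{per}(S+qI)=\sum_Aq^{N-|A|}\operatorname{per}S_A\le\sum_Aq^{N-|A|}\prod_{i\in A}m_i(r_i(A)+\tau)\prod_{i=1}^Ne^{-v_ir_i(A)}.$$

Sample $A'\subset A$ at rate $\tau$ and put $\hat r=r(A')/\tau$. Then $\mathbb E|\hat r_i-r_i(A)|^2\le\varepsilon/(\eta^2\tau)$. Hence some $A'$ has $|A'|\le3\tau N$ and $\|\hat r-r(A)\|_1\le\tau^2N$.

There are $e^{O(\tau\log(1/\tau))N}$ possible vectors $\hat r$. The sets $A$ assigned to one of them contribute at most
$$e^{O_q(\tau N)}\prod_i\big(q+m_i(\hat r_i+\tau)\big)e^{-v_i(\hat r_i+\tau)}.$$
The function $(q+m_ir)e^{-v_ir}$ has maximum $e^{w_i}$, attained at $r=m_i$. This proves (3). ∎

## 3. Creating Gaussian noise

Put $\varphi(w)=e^{-|w|^2/2}$ for $w\in\mathbb C$. Let $\omega$ have independent standard normal real and imaginary parts, so that $\varphi(w)=\mathbb Ee^{i\operatorname{Re}(\omega w)}$. Consider a function
$$\psi(u)=\int\big(1-\cos\operatorname{Re}(uw)\big)\,\Pi(dw)+v|u|^2,$$
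where $\Pi$ is a finite symmetric measure on $\mathbb C$ and $v\ge0$. Let $Z_t$ have characteristic function $\mathbb Ee^{i\operatorname{Re}(uZ_t)}=e^{-t\psi(u)}$. Set
$$L(t)=\mathbb E\varphi(Z_t)=\mathbb Ee^{-t\psi(\omega)},\qquad n=\mathbb E\psi(\omega).$$

**Lemma 2.** *There are absolute constants $c_0,p_0\in(0,1)$ such that, for $0<p\le p_0$,*
$$L(p)\ge\big(1+c_0\min(n,\sqrt n,p^{-1/2})\big)L(1).$$

*Proof.* Let $n_0$ be a large absolute constant, and first suppose $0<n\le n_0$. We have $\psi(u)\le C(1+|u|^2)n$, so $\mathbb E\psi(\omega)^2\le Cn^2$. Jensen's inequality, under the law of $\omega$ weighted by $\psi/n$, gives
$$L(p)-L(1)\ge(1-p)\,\mathbb E[\psi e^{-\psi}]\ge\tfrac12ne^{-Cn_0}.$$
This suffices, since $L(1)\le1$.

Now let $n>n_0$. By Minkowski's inequality $\sqrt\psi$ is subadditive. Hence, for one of the directions $\mathbf e\in\{1,i\}$, the function $\chi(s)=\psi(s\mathbf e)$ satisfies $n_*:=\max_{[0,1]}\chi\ge n/18$. Put $K=\min(1/p,n_*/2)$. It is enough to prove
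$$L(1)\le CK^{-1/2}L(p).\tag{6}$$

Let $\lambda(m)$ be the measure of $E=\{s\in[0,1]:\chi(s)\le m\}$. We claim that, for integers $k\ge1$,
$$\lambda(9k^2m)\ge\min(1,k\lambda(m)).$$
We may assume $D=\max E>0$. Kneser's inequality [K] says that $|A+B|\ge\min(D,|A|+|B|)$ for nonempty compact sets in $\mathbb R/D\mathbb Z$. So the $k$-fold sumset of $E$ modulo $D$ has measure at least $\min(D,k\lambda(m))$. Its representatives in $[0,D)$ have the form $e_1+\dots+e_k-jD$ with $e_1,\dots,e_k\in E$ and $0\le j\le k$, so they satisfy $\chi\le4k^2m$. This proves the claim if $k\lambda(m)<D$. Otherwise the representatives fill $[0,D)$, and adding multiples of $D$ gives $\chi\le9k^2m$ on $[0,kD]\supset[0,k\lambda(m)]$.

Since $\lambda(K)<1$, the claim with $k=\lfloor\sqrt{K/m}/3\rfloor$ gives
$$\lambda(m)\le6\sqrt{m/K}\,\lambda(\max(m,K)),$$
an inequality that is trivial when $k=0$. For $p\le1/32$ we also have $\lambda(\max(m,K))\le e^{2+m/16}\int_0^1e^{-2p\chi}$. Integrating against $\frac18e^{-m/8}dm$ yields
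$$\int_0^1e^{-\chi/8}\le CK^{-1/2}\int_0^1e^{-2p\chi}.\tag{7}$$

Let $J$ be a unit segment parallel to $\mathbf e$, and let $u_0$ minimize $\psi$ on $J$. By subadditivity,
$$\psi(u_0+s\mathbf e)\ge\tfrac12\psi(u_0)+\tfrac18\chi(s)\ \text{ on }J,\qquad\psi(u_0+s\mathbf e)\le2\psi(u_0)+2\chi(s)\ \text{ for all }s.$$
Thus (7) gives $\int_Je^{-\psi}\le CK^{-1/2}\int_{3J}e^{-p\psi}$, where $3J$ is the concentric segment of length three.

Tile each line parallel to $\mathbf e$ by unit segments, and use $e^{-s^2/2}\le Ce^{-s'^2/8}$ for $|s-s'|\le2$. We obtain $L(1)\le CK^{-1/2}\mathbb Ee^{-p\psi(\omega')}$, where $\omega'$ is $\omega$ with its $\mathbf e$-coordinate doubled. Finally,
$$\mathbb Ee^{-p\psi(\omega')}=\mathbb E\big[\varphi(Z_p)e^{-\frac32(\operatorname{Re}\mathbf eZ_p)^2}\big]\le L(p).$$
This proves (6). ∎

Let $\xi'$ be an independent copy of $\xi$, and put $\psi_0(u)=\frac12\mathbb E[1-\cos\operatorname{Re}(u(\xi-\xi'))]$. For some $a_0=a_0(\xi)\in(0,1)$ and all $u,w\in\mathbb C$,
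$$|\mathbb Ee^{i\operatorname{Re}(u\xi)}|\le e^{-\psi_0(u)},\qquad\mathbb E\psi_0(\omega w)\ge a_0\min(1,|w|^2).$$
From now on $p$ is a small constant and
$$\gamma=\sqrt p/(c_0a_0)<1.$$

**Lemma 3.** *Let $\psi(u)=t\sum_j\psi_0(uc_j)+v|u|^2$, where $t\in(0,1]$, $c_j\in\mathbb C$ and $v\ge0$. If $|\mathbb Ee^{i\operatorname{Re}(uZ)}|\le e^{-\psi(u)}$ for all $u$, then $\mathbb E\varphi(Z)\le\mathbb E\varphi(Z_1)$ and*
$$\mathbb E\varphi(Z)\le(1-\gamma)\,\mathbb E\varphi\Big(Z+\sum_j\beta_jg_jc_j\Big)+\gamma\,\mathbb E\varphi(Z_p).\tag{8}$$
*Here the $\beta_j$ are Bernoulli$(tp)$ and the $g_j$ are complex Gaussians of variance one, all independent of each other and of $Z$.*

*Proof.* The Fourier representation of $\varphi$ gives $A:=\mathbb E\varphi(Z)\le L(1)$.

If $g$ is a complex Gaussian of variance $V$, direct calculation gives $\mathbb E\varphi(w+g)\ge\varphi(w)/(1+V)\ge\varphi(w)(1-\min(1,V))$. Take $V=\sum\beta_j|c_j|^2$ and put $\bar n=\min(n,\sqrt n,p^{-1/2})$. Then
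$$\mathbb E\min(1,V)\le\min(1,pn/a_0)\le\sqrt p\,\bar n/a_0=\gamma c_0\bar n.$$
By Lemma 2, the right side of (8) is at least $A(1-\gamma-\gamma c_0\bar n)+\gamma(1+c_0\bar n)A=A$. ∎

We apply (8) first to rows and then to columns. The second pass puts noise on the rows destroyed by the first. The columns destroyed by the second pass keep some noise from the first.

**Proposition 4.** *There is a random matrix $M=M_0+G$ such that, for every $\theta>0$,*
$$\mathbb P(|\det Y|\le\theta)\le2\,\mathbb P(|\det M|<N\theta)+2e^{-N^2/2},\tag{9}$$
*and which has the following structure.*

- *There are sets $R,R'\subset[N]$, containing each index independently with probability $\gamma$, and independent Bernoulli$(p^2)$ variables $\beta_{ij}$. The objects $X,R,R',\beta$ are independent.*
- *$(M_0)_{ij}=Y_{ij}$ whenever $i\notin R$ and $j\notin R'$.*
- *Conditionally on a $\sigma$-field that determines $X,R,R',\beta,M_0$, the entries of $G$ are independent complex Gaussians. For $(i,j)\notin R\times R'$, the variance of $G_{ij}$ is at least $p\,s_{ij}\beta_{ij}$.*

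*Proof.* Write $\zeta^{(t)}_{ij}$ for independent variables with characteristic function $e^{-t\psi_0}$.

The determinant is linear in each row. Apply (8) to $Z=\theta^{-1}\det$ in each row in turn, with $t=1$ and $v=0$, conditioning on the other rows. This shows that $\mathbb E\varphi(\theta^{-1}\det)$ does not decrease when $Y$ is replaced by the matrix with entries
$$Y_{ij}+\sqrt{s_{ij}}\,\beta'_{ij}g'_{ij}\quad(i\notin R),\qquad\sqrt{s_{ij}}\,\zeta^{(p)}_{ij}\quad(i\in R),$$
where the $\beta'_{ij}$ are Bernoulli$(p)$.

Condition on $R$ and $\beta'$. The entries are then independent. Apply (8) to each column $j$ in turn, with $t=p$ and $v=\frac14\sum_{i\notin R}\beta'_{ij}|c_i|^2$, where $c_i$ is $\theta^{-1}\sqrt{s_{ij}}$ times the $(i,j)$ cofactor. For $j\notin R'$ this adds $\sqrt{s_{ij}}\beta''_{ij}g''_{ij}$ to each entry, with $\beta''_{ij}$ Bernoulli$(p^2)$. For $j\in R'$ it replaces each entry by
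$$\sqrt{s_{ij}}\big(\zeta_{ij}^{(p^2)}+\mathbf 1_{i\notin R}\sqrt p\,\beta'_{ij}g''_{ij}\big).$$

Call the result $M$, and let $G$ consist of the terms containing $g'$ or $g''$. For $j\notin R'$ put $\beta_{ij}=\beta''_{ij}$. For $j\in R'$ let $\beta_{ij}$ be $\beta'_{ij}$ times an independent Bernoulli$(p)$ variable. We have shown $\mathbb E\varphi(\theta^{-1}\det Y)\le\mathbb E\varphi(\theta^{-1}\det M)$, which implies (9). ∎

## 4. Determinants with Gaussian noise

For a square matrix $H$, a matrix $B\ge0$ and real vectors $x,y$, define
$$\mathcal Z(H,B)=\sum_{|I|=|J|}|\det H_{I,J}|^2\operatorname{per}B_{I^c,J^c},$$
$$F_H(x,y)=\log\sum_{|I|=|J|}|\det H_{I,J}|^2e^{x(I^c)+y(J^c)}.$$
The function $F_H$ is convex. It is nondecreasing and $1$-Lipschitz in each coordinate, and invariant under $(x,y)\mapsto(x+t\mathbf 1,y-t\mathbf 1)$. By the Cauchy–Binet formula,
$$e^{F_H(x,y)}=\frac{\det(HaH^*+b)}{\det a},\qquad a=\operatorname{diag}(e^{-y_j}),\quad b=\operatorname{diag}(e^{x_i}).\tag{10}$$

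**Lemma 5.** *Let $\delta,\tau\in(0,1)$. If $G$ has independent complex Gaussian entries with variances at least $B_{ij}/\tau$, then*
$$\mathbb P\big(|\det(H+G)|^2<e^{-(\delta+4\sqrt\tau)N}\mathcal Z(H,B)\big)\le e^{-c\delta^2N}.$$

*Proof.* For $0<s\le1/2$, $w\in\mathbb C$ and any complex Gaussian $g$,
$$\mathbb E|w+g|^{-s}\le(1+Cs^2)|w|^{-s},\qquad\mathbb E|w+g|^{-s}\le\mathbb E|g|^{-s}.$$
The second bound is the symmetric rearrangement inequality. For the first, the mean of $|1+u|^{-s}$ over $|u|=r\le1$ equals $\sum_k\binom{-s/2}k^2r^{2k}\le1+Cs^2$. The case $r>1$ follows from $|1+u|=r|1+1/u|$.

Fix $I,J$ with $|I^c|=|J^c|=k$. Use the first bound to remove the noise from each row in $I$. In each other row, use the second bound to remove everything except Gaussians of variance $B_{ij}/\tau$ in the columns $J^c$. The determinant now factors as $\pm\det H_{I,J}\det G'$, where $G'$ is a $k\times k$ Gaussian matrix.

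Following Barvinok [B], reveal the rows of $G'$ one by one. Successive conditional expectations of $|\det G'|^2$ have ratios of the form $\sum\lambda_l|g_l|^2$, with $\lambda_l\ge0$, $\sum\lambda_l=1$ and $g_l$ complex Gaussians of variance one. By convexity, each ratio has $(-s/2)$-th moment at most $\Gamma(1-s/2)\le2^s$. Hence
$$\mathbb E|\det(H+G)|^{-s}\le e^{Cs^2N}\,T_{I,J}^{-s/2},\qquad T_{I,J}=(4\tau)^{-k}|\det H_{I,J}|^2\operatorname{per}B_{I^c,J^c}.$$
Moreover $\mathcal Z(H,B)\le\max T_{I,J}\sum_k\binom Nk^2(4\tau)^k\le e^{4\sqrt\tau N}\max T_{I,J}$. Apply Markov's inequality, with $s$ a small multiple of $\delta$. ∎

The next lemma is a variant of the capacity inequality of Anari and Oveis Gharan [AO].

**Lemma 6.** *Let $f\ge0$ vanish wherever $B$ does, and have row sums $\alpha_i\le1$ and column sums $\alpha'_j\le1$. Then*
$$\log\mathcal Z(H,B)\ge\inf_{x,y}\Big[F_H(x,y)-\sum f_{ij}(x_i+y_j)\Big]+\sum f_{ij}\log\frac{B_{ij}}{f_{ij}}-\sum_i\Big(\alpha_i\log\frac e{\alpha_i}+\alpha'_i\log\frac e{\alpha'_i}\Big).$$

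*Proof.* A real polynomial is *stable* if it is zero or has no root with all coordinates in the open upper half-plane. Stability is preserved by products, real specialization and directional derivatives in nonnegative directions. Determinants of linear combinations of positive semidefinite matrices are stable. See [W].

We first claim that if $Q(s,t)=Q_0(t)+sQ_1(t)$ is stable with nonnegative coefficients and $\alpha\in[0,1]$, then
$$(\partial_s+\partial_t)Q(0,0)\ge(\alpha/e)^\alpha\inf_{s,t>0}\frac{Q(s,t)}{s^{1-\alpha}t^\alpha}.\tag{11}$$
After a small positive shift of both variables and a limit, we may assume $Q(0,0)=1$. Put $A=Q_0'(0)$ and $A'=Q_1(0)$. Since $Q_0$ is real-rooted, $Q_0(t)\le e^{At}$ for $t\ge0$. If $Q_1\ne0$, stability gives $\operatorname{Im}(Q_0/Q_1)\ge0$ in the upper half-plane, so $Q_1/Q_0$ is nonincreasing on $[0,\infty)$. Thus $Q\le e^{At}(1+A's)$, and the infimum is at most
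$$(e/\alpha)^\alpha\Big(\frac A\alpha\Big)^\alpha\Big(\frac{A'}{1-\alpha}\Big)^{1-\alpha}\le(e/\alpha)^\alpha(A+A').$$
This proves (11).

Now regard the diagonal entries of $a,b$ as variables, and consider the stable polynomial
$$\det(HaH^*+b)\cdot\prod_i\Big(b'_i+\sum_jB_{ij}a'_j\Big).$$
Applying $\prod_j(\partial_{a_j}+\partial_{a_j'})\prod_i(\partial_{b_i'}+\partial_{b_i})$ at the origin gives $\mathcal Z(H,B)$. The polynomial is affine in each $a_j$ and each $b_i'$. So we may apply (11) successively to the pairs $(s,t)=(a_j,a'_j)$ with exponent $\alpha'_j$, and $(s,t)=(b'_i,b_i)$ with exponent $\alpha_i$.

The resulting infimum splits into two factors. By (10), the first is the exponential of the infimum in the statement. The second is at least $\prod(B_{ij}/f_{ij})^{f_{ij}}$, because the weighted AM–GM inequality gives
$$b_i'+\sum_jB_{ij}a_j'\ge(b_i')^{1-\alpha_i}\prod_j(B_{ij}a'_j/f_{ij})^{f_{ij}}.\qquad∎$$

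## 5. Two lower bounds for $F$

The first bound treats weights of bounded range, simultaneously on principal submatrices of all sizes.

**Lemma 7.** *Fix $\Lambda,\delta,p>0$. There is a set $\mathcal B$ determined by $X$, containing each index independently with probability at most $p$, such that w.h.p.*
$$F_{Y_A}(x,y)\ge\log\operatorname{per}(S_A+qI)-\delta|A|$$
*for all $A\subset[N]\setminus\mathcal B$ and all $x,y$ for which the numbers $x_i,-y_i$ $(i\in A)$ lie in one interval of length $\Lambda$.*

*Proof.* Put $\eta=\delta e^{-\Lambda/2}/9$. By truncation, write $\xi=\xi^{\rm b}+\xi^{\rm t}$, with $\xi^{\rm b}$ bounded and $\mathbb E|\xi^{\rm t}|^2\le p\eta^2$. Put $i\in\mathcal B$ if $\sum_js_{ij}|\xi_{ij}^{\rm t}|^2>\eta^2$.

By translation invariance we may take the interval to be $[0,\Lambda]$. Fix any $A\subset[N]$ and $x,y$. Reveal the rows of $Y_A$ one at a time, and consider the Doob martingale of $e^{F_{Y_A}(x,y)}$. By (1), its initial value is at least $\operatorname{per}(S_A+qI)$.

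Let $\rho$ be the row being revealed. The Schur complement formula in (10) writes $e^F$ as a positive factor times $1+\rho Q\rho^*$, where $0\preceq Q\preceq e^\Lambda I$. Neither the factor nor $Q$ depends on $\rho$. After averaging over the later rows, the ratio of successive martingale values is therefore
$$\frac{1+\|\rho T\|^2}{1+\mathbb E_\rho\|\rho T\|^2},$$
where $T$ is determined by the past and $\|T\|^2\le e^\Lambda$. This ratio is always at least $e^{-h}$, where $h=\log(1+(1+q)e^\Lambda)$.

Let $\rho^{\rm b}$ be the same row with $\xi^{\rm b}$ in place of $\xi$. Say that the step *fails* if
$$\|\rho^{\rm b}T\|<(\mathbb E_\rho\|\rho^{\rm b}T\|^2)^{1/2}-\eta.$$
The left side is a convex, $\sqrt{\varepsilon e^\Lambda}$-Lipschitz function of independent bounded variables. By Talagrand's inequality [Ta] it has subgaussian fluctuations of size $O(\sqrt\varepsilon)$. So the conditional failure probability is at most $e^{-c/\varepsilon}$.

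If the row is outside $\mathcal B$ and the step does not fail, the logarithm of the ratio is at least $-3\eta e^{\Lambda/2}=-\delta/3$. Here we used the triangle inequality and the fact that $\log(1+t^2)$ is $1$-Lipschitz.

The probability of at least $\delta|A|/(3h)$ failures is at most $(2e^{-c'/\varepsilon})^{|A|}$. Outside this event, if $A\cap\mathcal B=\emptyset$, the desired bound holds with $2\delta/3$ in place of $\delta$.

Take a union bound over nonempty $A$ and over a grid of mesh $\delta/6$ for the $2|A|$ coordinates. The total probability is at most $\sum_{k\ge1}(CNe^{-c'/\varepsilon})^k$. The Lipschitz property extends the bound from the grid to all $x,y$. ∎

The second bound reduces arbitrary weights to weights of bounded range. Given intervals $\mathcal I_i=[l_i,r_i]$, write $F_H(\mathcal I)=F_H(l,-r)$.

**Lemma 8.** *Suppose every column of $H$ has squared norm at most $K-1$. Let $u_k=u+k\Lambda$ $(k\in\mathbb Z)$ avoid all the endpoints $l_i,r_i$. Put $\mathcal I^k_i=\mathcal I_i\cap[u_k,u_{k+1}]$ and $A_k=\{i:\mathcal I_i^k\ne\emptyset\}$. Then*
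$$F_H(\mathcal I)\ge\sum_kF_{H_{A_k}}(\mathcal I^k)-K\sum_{k,i}e^{-\operatorname{dist}(u_k,\mathcal I_i)}.$$

*Proof.* It suffices to make one cut, at the point $0$, with error $K\sum_ie^{-\operatorname{dist}(0,\mathcal I_i)}$. We can then cut repeatedly, since shrinking the intervals only reduces later errors.

Let $a_i=e^{r_i}$, $b_i=e^{l_i}$, $A_+=\{i:r_i>0\}$ and $A_-=\{i:l_i<0\}$. Define
$$Q=HaH^*+b,\qquad Q_+=H_{A_+}aH_{A_+}^*+\max(b,1),\qquad Q_-=H_{A_-}\min(a,1)H_{A_-}^*+b,$$
with the diagonal matrices restricted as appropriate. The denominators in (10) for the two pieces multiply to $\det a$. So we must compare $\det Q$ with $\det Q_+\det Q_-$.

Write $\det Q=\det(I+Q)\cdot\det(Q(I+Q)^{-1})$. Schur complements of $I+Q$ dominate the identity, so
$$\det(I+Q)\ge\det\big((I+Q)_{A_+}\big)\ge\det Q_+.$$

The second factor is monotone in $Q$. Let $T$ consist of the columns $A_-$ of $H\min(a,1)^{1/2}$. Then $Q\succeq Q_0:=TT^*+b$, and
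$$\det Q_0\ge\det Q_-\prod_{i\notin A_-}b_i,\qquad\det(I+Q_0)\le e^{\|T\|_{\rm HS}^2}\prod_i(1+b_i).$$
The first inequality keeps only the Cauchy–Binet terms that use rows of $T$ in $A_-$. Hence the second factor is at least
$$\det Q_-\cdot\exp\Big(-\|T\|^2_{\rm HS}-\sum_{i\in A_-}b_i-\sum_{i\notin A_-}b_i^{-1}\Big).$$
On $A_-$ we have $b_i\le\min(a_i,1)=e^{-\operatorname{dist}(0,\mathcal I_i)}$. Off $A_-$ we have $b_i^{-1}=e^{-\operatorname{dist}(0,\mathcal I_i)}$. This gives the stated error. ∎

## 6. Proofs of Theorems C and A

### Proof of Theorem C

The upper tail follows from (1) and Markov's inequality. For the lower tail, fix $\delta\in(0,1)$, take $p$ sufficiently small, and put $\Lambda=p^{-2}$. In this proof the constants in $O(\cdot)$ depend only on $\xi,\kappa,z$. Take $w_i$ from Lemma 1, $M$ from Proposition 4 and $\mathcal B$ from Lemma 7.

**Step 1: a typical event.** Let $V$ be the set of $i\notin R\cup R'\cup\mathcal B$ for which column $i$ of $X$ has squared norm at most $1/p$. Then $V$ is independent of $\beta$, and $(M_0)_V=Y_V$. Define the symmetric matrix
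$$P_{ij}=p^{-4}s_{ij}\beta_{ij}\beta_{ji}\quad(i\ne j),\qquad P_{ii}=0.$$

W.h.p. the conclusion of Lemma 7 holds, together with the following.

- (a) $S(i,V^c)\le5\gamma$ for all $i$. Consequently $|V^c|\le5\gamma N/\kappa$.
- (b) $\pi_i:=P(i,V)\in[\kappa/2,2]$ and $P(i,V^c)\le6\gamma$ for all $i$.
- (c) For every partition of every subset of $[N]$, $S(\mathrm{cut})\le P(\mathrm{cut})+\gamma N$. Here "cut" is the set of ordered pairs lying in different parts.

These are Chernoff bounds for sums of independent terms of size at most $2\varepsilon/p^4$. For (a), note that $V^c$ is a union of four sets, each with independent memberships of probability at most $\gamma$. For (b), condition on $V$. For (c), each of the at most $(N+1)^N$ partitions fails with probability at most $e^{-cN/\varepsilon}$. We work on this event.

**Step 2: the matrices $f$.** Put $B_{ij}=p^2s_{ij}\beta_{ij}$ outside $R\times R'$, and $B_{ij}=0$ on $R\times R'$. Let $\mathcal F$ be the compact convex set of matrices $f$ that vanish on $V^c\times V^c$ and satisfy
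$$f_{ij}=f_{ji}=P_{ij}/\pi_i\quad(i\notin V,\ j\in V),\qquad\gamma P_{ij}\le f_{ij}\le3\gamma P_{ij}\quad(i,j\in V).$$
The row and column sums of such an $f$ equal $1$ on $V^c$ and are at most $18\gamma/\kappa$ on $V$. Also $f\le2\kappa^{-1}p^{-6}B$.

The bracket in Lemma 6 is affine in $f$ and convex in $(x,y)$. That lemma and Sion's minimax theorem therefore give
$$\log\mathcal Z(M_0,B)\ge\inf_{x,y}\max_{f\in\mathcal F}\Big[F_{M_0}(x,y)-\sum f_{ij}(x_i+y_j)\Big]-O\big(\gamma\log\tfrac1p\big)N.\tag{12}$$

Fix $x,y$, and put
$$d_i=x_i+y_i,\qquad T=\sum_{i,j\in V}P_{ij}|x_i+y_j|.$$
Let $\alpha_i$ be the row sums of the symmetric member of $\mathcal F$ that equals $2\gamma P$ on $V\times V$. Then $\gamma\kappa\le\alpha_i\le18\gamma/\kappa$ on $V$, and
$$\min_{f\in\mathcal F}\sum f_{ij}(x_i+y_j)=d(V^c)+\sum_{i\in V}\alpha_id_i-\gamma T.$$
Restricting to $I,J\subset V$ shows $F_{M_0}\ge d(V^c)+F_{Y_V}$. Thus the maximum in (12) is at least
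$$F_{Y_V}(x,y)-\sum_{i\in V}\alpha_id_i+\gamma T.\tag{13}$$

**Step 3: a bound for all $x,y$.** Let $E=\{i\in V:d_i>4C_q\}$ and $V'=V\setminus E$. For $i\in V'$ define
$$\mathcal I_i=[\min(x_i,-y_i),\,-y_i].$$
These intervals have total length $D=\sum_{i\in V'}\max(-d_i,0)$. By restriction and monotonicity,
$$F_{Y_V}(x,y)\ge d(E)+F_{Y_{V'}}(\mathcal I).$$

Apply Lemma 8 with $K=O(1/p)$ and $u$ uniform in $[0,\Lambda]$. The mean error is at most $K(D+2N)/\Lambda=O(p)(D+N)$. By Lemma 7 and (4),
$$\sum_kF_{Y_{A_k}}(\mathcal I^k)\ge\sum_k\sum_{i\in A_k}\big(w_i-2\delta-C_qS(i,A_k^c)\big).\tag{14}$$

Let $k(i)$ be the index of the window $[u_k,u_{k+1}]$ containing $-y_i$. Each term of (14) is at least $-4C_q$, and the mean number of terms with $k\ne k(i)$ is $D/\Lambda$. The terms with $k=k(i)$ sum to at least
$$\sum_{i=1}^Nw_i-2\delta N-2C_q(|V^c|+|E|)-C_qS(\mathrm{cut}),$$
where the cut comes from partitioning $V'$ by the values $k(i)$.

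Two indices $i,j$ are separated with probability at most $|y_i-y_j|/\Lambda\le(|x_i+y_j|+|d_i|)/\Lambda$. So (b) and (c) give
$$\mathbb E_uS(\mathrm{cut})\le\gamma N+(T+2D+8C_qN)/\Lambda.$$
Averaging over $u$, we conclude that
$$F_{Y_V}(x,y)\ge\sum_{i=1}^Nw_i-(2\delta+O(\gamma))N+\sum_{i\in E}(d_i-2C_q)-O(p)(T+D).$$

On $E$ we have $d_i-2C_q\ge d_i/2\ge\alpha_id_i$. On $V'$ we have $\sum\alpha_id_i\le O(\gamma N)-\gamma\kappa D$. Since $\gamma$ is of order $\sqrt p$, the quantity $\gamma T+\gamma\kappa D$ absorbs $O(p)(T+D)$. Therefore (13) is at least $\sum_iw_i-(2\delta+O(\gamma))N$, for every $x,y$.

**Step 4: conclusion.** By (12) and (3), w.h.p.
$$\log\mathcal Z(M_0,B)\ge2NU_S(z)-3\delta N-O\big(\gamma\log\tfrac1p\big)N.$$
Apply Lemma 5 conditionally, with $\tau=p$. For small $p$ it gives $\log|\det M|^2\ge2NU_S(z)-5\delta N$ w.h.p. By (9), $\log|\det Y|^2\ge2NU_S(z)-6\delta N$ w.h.p. Since $\delta$ was arbitrary, Theorem C follows. ∎

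### Proof of Theorem A

Put $u_N(z)=\frac1N\log|\det(X-z)|$. By Theorem C, the Borel–Cantelli lemma and Fubini's theorem, almost surely $u_N-U_S\to0$ at almost every $z$.

A nonnegative permanent lies between its diagonal product and the product of its row sums. Hence
$$\log|z|\le U_S(z)\le\tfrac12\log(1+|z|^2).\tag{15}$$
The mean value inequality and (1) then give $\mathbb E\sup_{|z|\le r}|\det(X-z)|^2\le C_r^N$. So almost surely the $u_N$ are locally uniformly bounded above.

A sequence of subharmonic functions that is locally uniformly bounded above, and has no subsequence tending locally uniformly to $-\infty$, is precompact in $L^1_{\rm loc}$ [Hö, Theorem 4.1.9]. Thus $u_N-U_S\to0$ in $L^1_{\rm loc}$. Taking Laplacians, $\mu_X-\nu_S\to0$ as distributions.

By (15) and the convexity of $U_S$ in $\log|z|$, we have $\nu_S(|z|>r)\le1/\log r$ for $r>1$. This tightness extends the convergence to bounded continuous functions. If $S$ is doubly stochastic, then $U_S\to U_\circ$ by Lemma 1. ∎

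By passing to subsequences, the same argument gives convergence in probability whenever $u_N-U_S\to0$ in measure, jointly in the matrix and in $z$ on each disk.

## 7. Proof of Theorem B

By Theorem A and a subsequence argument, we may assume $N\ge e^{\sqrt W}$. The upper bound $u_N\le U_\circ+o(1)$ in probability follows from (1) and Lemma 1. It also holds for non-periodic bands, whose permanents are smaller. We prove the lower bound.

Let $\sigma=(2W+1)^{-1/2}$. From now on $Y$ is the non-periodic band matrix on $\{1,2,\dots\}$, minus $zI$. Write $\Delta_I=\det Y_I$ and $\Delta_n=\Delta_{[n]}$. Fix $\delta>0$ and put $\ell=W^5$.

Let $I$ be an interval with $\ell/3\le|I|\le\ell$. Apply Theorem C to $I$, and (4) to the periodic profile on $2\ell$ sites. This gives
$$\mathbb P\big(\log|\Delta_I|<(U_\circ-\delta)|I|\big)\le e^{-cW}.\tag{16}$$

**Lemma 9.** *Let $H$ be a finite shifted band matrix as above, periodic or not. Let $H'$ be obtained by deleting $W$ consecutive rows and the same columns. Conditionally on the entries outside the corresponding $W\times W$ block, for large $W$,*
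$$\mathbb P\big(|\det H|<e^{-W^2}|\det H'|\big)\le W^{-10}.$$

*Proof.* We may assume $\theta:=e^{-W^2}|\det H'|>0$. Apply the first assertion of Lemma 3 to $\theta^{-1}\det H$ in each of the $W$ rows, treating all entries outside the block as constants. This replaces the block by $\sigma\zeta$, where $\zeta=(\zeta^{(1)}_{ij})$, and the rest of these rows by zero. So the probability is at most $2\,\mathbb E\varphi(e^{W^2}\det(\sigma\zeta))$.

The entries of $\zeta$ are i.i.d. with finite nonzero variance. For such matrices, [TV1, Theorem 2.1] gives a constant $C$ such that the least singular value exceeds $W^{-C}$ with probability $1-O(W^{-11})$. The lemma follows. ∎

Deleting $W$ consecutive sites opens the ring. It therefore suffices to bound $\Delta_{N-W}$ from below.

### The case $\mathbb E\log(1/|\xi|)<\infty$

Call a set $J$ of $n$ columns *admissible* if $[n-W]\subset J\subset[n+W]$, where $[k]=\emptyset$ for $k\le0$. Write $m(J)=|\det Y_{[n],J}|$, and let $D_n$ be its maximum over admissible $J$ of size $n$. Thus $D_0=1$ and $D_n\ge|\Delta_n|$.

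The extreme columns of row $n+1$ are $k=n+1-W$ and $k'=n+1+W$. Put
$$\Theta_{n+1}=\frac{2\big(1+\sum_j|Y_{n+1,j}|\big)}{\min(1,|Y_{n+1,k}|,|Y_{n+1,k'}|)}.$$
If $k\le0$, omit that entry and regard $k$ as belonging to every $J$. By hypothesis, $\log\Theta_{n+1}$ is at most $C\log W$ plus a variable from a uniformly integrable family.

Let $J$ be admissible of size $n$, with $k\notin J$. Expanding along the last row shows that
$$m(J\cup k)\ge\frac{m(J)}{\Theta_{n+1}}\quad\text{or}\quad m\big((J\cup k)\setminus j\big)\ge\frac{m(J)}{\Theta_{n+1}}\ \text{ for some }j\in J,\ j>k.\tag{17}$$
If instead $k\in J$, then $J\cup k'$ is admissible and $m(J\cup k')=|Y_{n+1,k'}|\,m(J)$. Combining these facts gives
$$D_{n+1}\ge\Theta_{n+1}^{-2}D_n.\tag{18}$$

**Recovery of the principal minor.** We claim that, given the first $n$ rows,
$$|\Delta_{n+W}|\ge e^{-2W^3}D_n\quad\text{with probability at least }c(\xi)>0.\tag{19}$$
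Start from a set $J$ attaining $D_n$. Add $W$ rows one at a time, keeping $J$ admissible and contained in $[n+W]$. With probability $1-o(1)$, all these rows have $\Theta\le e^{W^2}$. At each step let $k$ be the leftmost column of the new row.

Suppose that $k\notin J$ and that every exchanged set in (17) has minor smaller than $e^{-W^2}m(J)$. Then we add $k$ to $J$. If $\Theta\le e^{W^2}$, this loses a factor of at most $e^{W^2}$.

Otherwise, before looking at the new row, we can arrange $k\in J$ at the same cost. Condition on the entries of the new row in the columns $J$. If $r$ columns $j\in[n+W]\setminus J$ remain, the $r$ numbers $m(J\cup j)$ are independent, and each has the form $\sigma m(J)|\xi_j-t_j|$ with $t_j$ fixed. Choose $a\in(0,1)$ with $\inf_t\mathbb P(|\xi-t|\ge a)\ge a$. With probability at least $1-(1-a)^r$, we can add a column at a further loss of at most $1/(a\sigma)$.

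All steps succeed with probability at least $\prod_{r\ge1}(1-(1-a)^r)-o(1)$, and the final set is $[n+W]$. This proves (19).

**Growth over one block.** Starting at time $n$, make up to $W$ consecutive attempts at (19). By (18) and Markov's inequality, with conditional probability $1-O(W^{-2}\log W)$ we reach a stopping time $n'\le n+W^2$ with $|\Delta_{n'}|\ge e^{-2W^4}D_n$.

The later rows are still fresh. Apply Lemma 9 to the sites $(n',n'+W]$ inside $Y_{[n+\ell]}$. Deleting them leaves $Y_{[n']}\oplus Y_{(n'+W,n+\ell]}$, and (16) applies to the second summand. So, given the first $n$ rows,
$$|\Delta_{n+\ell}|\ge e^{(U_\circ-2\delta)\ell}D_n\quad\text{with probability at least }1-1/W.\tag{20}$$

On the exceptional event we use (18) and uniform integrability. This gives, uniformly in $n$,
$$\mathbb E\Big((U_\circ-2\delta)\ell-\log\frac{D_{n+\ell}}{D_n}\Big)_+=o(\ell).$$
Sum over consecutive blocks, using (18) for an initial incomplete block. We get $\log D_{N-W-\ell}\ge(U_\circ-3\delta)N$ with probability $1-o(1)$. One more application of (20) gives the required bound on $\Delta_{N-W}$.

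### The case $\mathbb P(\xi=0)>0$

First let $\ell\le n\le e^{W^3}$. Take $z$ uniformly distributed in a fixed disk, independently of the matrix. For an interval $I$ define the deficit
$$\mathcal E(I)=\big((U_\circ-\delta)|I|-\log|\Delta_I|\big)_+.$$
We have $\mathbb E_z\log^2|\lambda-z|\le C(1+|\lambda|^2)$. Schur's inequality $\sum|\lambda_i|^2\le\|X_I\|_{\rm HS}^2$ therefore gives $\mathbb E\,\mathcal E(I)^2\le C|I|^2$.

Bisect $[n]$ by deleting its $W$ middle sites, and repeat until all pieces have length between $\ell/3$ and $\ell$. The resulting tree has $O(W^3)$ levels and $O(n/\ell)$ nodes. Call an internal node *bad* if the event in Lemma 9 occurs there, and a leaf *bad* if the event in (16) occurs. Descending the tree and stopping at bad nodes gives
$$\mathcal E([n])\le O(W^2n/\ell)+\sum_{I\text{ bad}}\mathcal E(I).$$
By Cauchy–Schwarz, the internal nodes contribute $O(W^3\cdot W^{-5}n)$ in expectation, and the leaves contribute $o(n)$. So $\mathbb E\,\mathcal E([n])=o(n)$. This proves the circular law for non-periodic bands of these lengths, and for the ring when $N\le e^{W^3}$.

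Now let $N>e^{W^3}$. Divide the ring into intervals of length between $e^{W^3}/3$ and $e^{W^3}$. Call a bond a *break* if all entries crossing it vanish. This has probability $\mathbb P(\xi=0)^{W(W+1)}$, independently for bonds $2W$ apart.

The sites between the first and last break of an interval form a direct summand both of $X$ and of that interval's submatrix. The expected number of other sites in the interval is $e^{O(W^2)}$. Hence $\mu_X$ is within $o(1)$, in expected total variation, of the weighted average of the eigenvalue distributions of the intervals. These obey the circular law, uniformly over the allowed lengths. ∎
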